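\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\Pw}{\mathbb P_\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}

\title{Airy process in randomly weighted lozenge tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a KPZ universality theorem for lozenge tilings whose log-weights are i.i.d.\ with an arbitrary bounded, non-constant law. Near a straight side of a domain of size $N$, on the scale $N^{2/3}$, the lozenges are described by one universal interlacing array, which replaces the GUE--corners process. The logarithm of the quenched law of the turning point converges to the parabolic Airy$_2$ process plus an independent Brownian motion. The centering and a bounded scale factor depend on the weights far from the side. We show that this factor is positive for sufficiently elongated domains of fixed shape, including hexagons.
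\end{abstract}

\tableofcontents

\section{Introduction}

The disordered region of a random lozenge tiling meets a straight side of the domain at a \emph{turning point}. Under the uniform measure, the lozenges near this point fluctuate on the scale $N^{1/2}$ and converge to the GUE--corners process. This was discovered in \cite{JN,OR}, proved for trapezoids in \cite{GP,No}, and extended to general domains by Aggarwal and Gorin \cite{AG}.

Independent random weights change the picture. Duits and Van Peski \cite{DVP} matched turning points of the Aztec diamond with Gamma weights to integrable polymers, and deduced fluctuations of order $N^{2/3}$. They suggested that this exponent is generic for random weights. For a general law, however, neither their matching nor the formulas of \cite{GP,No} are available. In this paper we find the limit law for lozenge tilings with general weights. It is the following object.

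\begin{definition}\label{def}
A \emph{row} of rank $k$ is a vector $\mu_1\le\dots\le\mu_k$. A \emph{pattern} of rank $k$ is a real array $x=(x_i^j)_{1\le i\le j\le k}$ with $x_i^{j+1}\le x_i^j\le x_{i+1}^{j+1}$. For independent two-sided standard Brownian motions $B_j$, put
\begin{equation}\label{H}
H(x)=\sum_{j=1}^k\Big(\sum_{i=1}^j B_j(x_i^j)-\sum_{i=1}^{j-1}B_j(x_i^{j-1})\Big).
\end{equation}
Let $\mathcal S$ be an independent extended Airy sheet \cite{DZ}, and set $\mathcal E_k(x)=\mathcal S(0^k,x^k)+\sqrt2\,H(x)$. The \emph{KPZ--corners process} $\zeta=(\zeta_i^j)$ is the array whose first $k$ rows have the law of the maximizer of $\mathcal E_k$, for each $k$.
\end{definition}

Uniqueness of the maximizer and consistency in $k$ are checked in Section \ref{sec:proof}. For $k=1$ we have $\mathcal E_1(y)=\mathcal A_2(y)-y^2+\sqrt2B_1(y)$, where $\mathcal A_2$ is the Airy$_2$ process. The density of $\zeta_1^1$ is a rescaling of the Pr\"ahofer--Spohn function \cite{MT}.

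As an example, take a hexagon with vertical sides $\Lambda n$ and the other four sides $n$. Here $\Lambda$ is a constant which is large enough for the given law of the weights. Let $y_i^k$ be the positions of the horizontal lozenges on the $k$th vertical line from the left side. Our theorem gives $m_n$ and $s_n\asymp n^{2/3}$, which do not depend on the weights near this side, such that
\[
\big(s_n^{-1}(y_i^k-m_n)\big)_{1\le i\le k}\longrightarrow(\zeta_i^k)_{1\le i\le k}
\]
in finite-dimensional distributions. The strength of the disorder is fixed, and so is the shape of the domain. In comparison, the universality theorems of \cite{BS,BM} for last passage percolation require rectangles whose aspect ratio grows as a power of the size.

We explain the method briefly. Near the turning point the lozenges are far apart, so the weights can be replaced by Brownian motions and the measure by its ground state. The difficulty is that the rest of the tiling imposes an unknown boundary condition. We compare this condition with two solvable ones, which are mirror images of each other. Planarity limits how often the resulting free energy profiles can cross, as in Sturm's theory of zeros. This forces the unknown profile to be a parabola on large scales, and then traps it between two Airy processes on small scales. A multiscale argument shows that the curvature of the parabola is nearly conserved from the macroscopic scale downwards.

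The solvable boundary conditions come from the Brownian Burke theorem \cite{OY1}; related constructions appear in \cite{DV2}. The deletion of one path from a disjoint family, used in Appendix \ref{app:edge}, is adapted from \cite{BGHH}.

Two questions remain open. As in \cite{AG}, the general theorem allows the scale factor to vanish. We prove that it is positive only for elongated domains, and so not for the regular hexagon. We also do not prove that the centering and the scale factor can be taken deterministic.

\subsection*{Notations}
Constants $c$ (small) and $C$ (large) may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$. Ranks that grow with $N$ lie between $N^{10^{-6}}$ and $N$. Positions and lengths are bounded by powers of $N$, so estimates which hold w.o.p.\ may be used simultaneously on fine grids of these parameters. For a row $\lambda$, we write $|\lambda|$ for the sum and $\bar\lambda$ for the mean of its entries.

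\section{Setup and main results}

\subsection{Tilings and weights}

A \emph{trapezoid} has a vertical side of length $A$ and two adjacent sides of length $L$, each at 120 degrees to it and extending to the right. Put $N=A+L$. We consider tileable simply connected domains which contain such a trapezoid and have these three sides on their boundary. The rest of the domain is arbitrary. In every tiling, the $k$th vertical line, $k\le L$, crosses $k$ horizontal lozenges. Their positions $0\le y_1^k<\dots<y_k^k<A+k$ satisfy $y_i^{k+1}\le y_i^k<y_{i+1}^{k+1}$. We call such integer arrays \emph{lattice patterns}.

Give each lozenge the weight $e^{\omega}$, where the variables $\omega$ are i.i.d., bounded, and have variance $\theta^2>0$. The \emph{quenched measure} $\Pw$ picks a tiling with probability proportional to the product of its weights.

Each position $u$ on the $k$th vertical line is a side of one triangle to the left of that line. Three lozenges can cover this triangle: a horizontal one, a descending one and an ascending one. Their log-weights $\omega_k^0(u),\omega_k^-(u),\omega_k^+(u)$ form \emph{column} $k$. Let $\cF_K$ be generated by all weights outside the first $K$ columns.

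\subsection{Convergence to the KPZ--corners: statements}

\begin{theorem}\label{main}
Fix the law of $\omega$ and $c_0>0$. Take a sequence of domains as above with $N\to\infty$ and $L\ge c_0N$, and put $K=\lceil N^{1/600}\rceil$. There are $\cF_K$-measurable variables $m_N\in\mathbb R$ and $\sigma_N\in[0,C]$ such that the following holds for every $k$.
\begin{enumerate}
\item[(a)] The L\'evy--Prokhorov distance between the conditional law of
$\big(N^{-2/3}(y_i^j-m_N)\big)_{i\le j\le k}$ given $\cF_K$ and the law of $\sigma_N(\zeta_i^j)_{i\le j\le k}$ tends to $0$ in probability. In the second law $\sigma_N$ is held fixed.
\item[(b)] Fix $\eps>0$ and put $s=\sigma_NN^{2/3}$. On the event $\sigma_N\ge\eps$, the conditional law given $\cF_K$ of the function
\[
x\longmapsto\frac1{\theta\sqrt s}\log\Pw\Big(|y_i^j-m_N-sx_i^j|\le\sqrt N\text{ for all }i\le j\le k\Big)
\]
converges in probability to the law of $\mathcal E_k-\max\mathcal E_k$, in the topology of locally uniform convergence on patterns.
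\item[(c)] For each $\kappa>0$ there is $\eps_0>0$, depending only on $\kappa$ and the law of $\omega$, with the following property. Suppose that $L\le\eps_0N$ and that $\sum_i|y_i^L-\bar y^L|\ge\kappa LN$ with probability tending to $1$. Then $\sigma_N\ge c$ with probability tending to $1$.
\end{enumerate}
\end{theorem}

\begin{example}
A trapezoid with prescribed top row $y^L$ is an admissible domain. Up to forced lozenges, the hexagon of the introduction is such a trapezoid, with $L=2n$ and $N=(\Lambda+2)n$. Its top row consists of the $n$ lowest and the $n$ highest positions. Part (c) applies with $\kappa=1/4$ once $\Lambda\ge2/\eps_0$.
\end{example}

\section{Brownian patterns}\label{sec:BM}

\subsection{Statement of the quadratic approximation}

Draw horizontal lines $1,\dots,K$, one above another, and let line $j$ carry $B_j$. A pattern defines paths $z_p(j)=x^j_{j+1-p}$, $p\le j\le K$. Path $p$ enters line $p$ from the left. It follows each line $j$ up to time $z_p(j)$ and then steps up. Interlacing says that the paths move rightwards and share no horizontal segment.

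Thus patterns are the integer flows in a planar network. Horizontal edges have capacity one and upward edges have unlimited capacity. Up to a constant, $H$ is the sum of the Brownian increments along the flow. We call $x^1$ the \emph{tip}.

An \emph{exterior} of rank $K$ is a weighted planar network attached above line $K$, with fixed sinks. It may contain finitely many further lines and is otherwise finite. We identify it with the function $G(\lambda)\in[-\infty,\infty)$, the largest weight of a flow from the row $\lambda$ to the sinks. It is \emph{supported in} $I$ if $G$ is finite only on rows in $I$. A prescribed top row $\lambda$ is an example, and we denote this exterior by $\lambda$.

Let $F_k(\mu)$ be the maximum, over patterns with $x^k=\mu$, of $G(x^K)$ plus the terms $j>k$ of \eqref{H}. Put
\[
F=F_1,\qquad \varphi(a)=\max_y\big(F(y)+ay\big).
\]
A pattern is \emph{$E$-optimal for the tilt $a$} if it maximizes $G(x^K)+H(x)-\iota B_1(x^1)+ax^1$ up to an error $E$, for $\iota=0$ or for $\iota=1$. The word \emph{optimal} alone means $E=a=\iota=0$.

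\begin{prop}\label{quad}
Let $I$ be an interval of length $K$, and let $h=K^{-2/9}$. W.o.p., the following holds for all exteriors of rank $K$ supported in $I$ simultaneously. The numbers
\[
m(G)=\frac{\varphi(h)-\varphi(-h)}{2h},\qquad \tau(G)=\frac{\varphi(h)+\varphi(-h)-2\varphi(0)}{2h^2}
\]
satisfy $0\le\tau\le CK$ and
\begin{equation}\label{P}
|\varphi(a)-\varphi(0)-ma-\tau a^2|\le C\big(K|a|^3+K^{1/3}\log^6N\big),\qquad |a|\le c.
\end{equation}
\end{prop}

An interval of length $W$ reduces to this case by Brownian scaling. With $\ell=W/K$, lengths scale by $\ell$, weights by $\ell^{1/2}$, and $\tau$ by $\ell^{3/2}$. In particular $\tau\le CT$, where $T=W^{3/2}K^{-1/2}$. By \eqref{P}, changing $W$ by a bounded factor changes $\tau$ by only $O(TK^{-1/6})$.

\subsection{Flows}

We use three standard facts.

First, w.o.p., the weight of every path on the first $j$ lines in a time interval of length $d$ is at most
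\begin{equation}\label{path}
C\sqrt{(j+\log^2N)\,d}
\end{equation}
in absolute value. This follows from Gaussian concentration. Here $d\ge N^{-10}$, and $\log N$ is replaced by $\log d$ for very large $d$.

Second, $H(x\vee x')+H(x\wedge x')=H(x)+H(x')$. Hence, if $\lambda\le\lambda'$ entrywise, then $\varphi_{\lambda'}-\varphi_\lambda$ is nondecreasing.

Third, suppose that one source of an optimal flow is moved to a feasible point on its right. The flow can then be re-optimized along one simple path. By planarity, the new rows $x'$ \emph{interlace} with the old ones: $x_i^j\le x_i'^j\le x_{i+1}^j$.

The next lemma is our main tool.

\begin{lemma}\label{cross}
Let $G,G'$ be exteriors over the same lines, and fix a row $\nu$ of rank $k-1$. Put $f(y)=F_k(\nu\cup y)$, $f'(y)=F_k'(\nu\cup y)$ and $D=f-f'$. Suppose that $y_1<\dots<y_q$ and
\[
D(y_1)<D(y_2)>D(y_3)<\cdots.
\]
Let $P_i$ be an optimal flow of finite weight from $\nu\cup y_i$, taken for $G$ if $i$ is even and for $G'$ if $i$ is odd. Then there are points $u_1<\dots<u_q$ such that $u_i$ occurs more often in the top row of $P_i$ than in that of one of $P_{i\pm1}$.

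For $k=1$ the same holds if $\varphi-\varphi'$ alternates in this way at $a_1<\dots<a_q$. In that case $y_i$ is a maximizer for $\varphi(a_i)$ if $i$ is even, and for $\varphi'(a_i)$ if $i$ is odd.
\end{lemma}

\begin{proof}
Keep only the sources and the times at which some $P_i$ changes line. The networks become finite, and the $P_i$ remain optimal. Replace values $-\infty$ of $f,f'$ by a very negative number.

In the network for $G$, let an extra source send one unit to a point $y_i$ of its choice, at the price $f(y_i)$. The optimum is $0$, and each even $P_i$ attains it. Linear programming duality gives a potential $\pi$ on the vertices with two properties.
\begin{itemize}
\item The reduced weight $w(e)+\pi(\mathrm{head})-\pi(\mathrm{tail})$ is nonnegative on edges used by an even $P_i$. It is nonpositive on edges which this flow does not saturate.
\item $\pi(y_i)\le f(y_i)$, with equality for even $i$.
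\end{itemize}
Define $\pi'$ in the same way from $G'$ and the odd indices, and set $\Delta=\pi-\pi'$. Then $\Delta(y_i)\ge D(y_i)$ for even $i$, and $\Delta(y_i)\le D(y_i)$ for odd $i$.

Let $i$ be even and $j=i\pm1$. On lines $k+1,\dots,K$, the function $\Delta$ is nondecreasing along the signed flow $P_i-P_j$. This flow has sources at $y_i$ and the top row of $P_j$. It has sinks at $y_j$ and the top row of $P_i$. Since $\Delta(y_i)>\Delta(y_j)$, following it forwards from $y_i$ cannot lead to $y_j$. We therefore reach a top point $u_i$ along a path on which $\Delta\ge\Delta(y_i)$. Following it backwards from $y_j$, we reach a top point $u_j$ along a path on which $\Delta\le\Delta(y_j)$. Paths with consecutive indices are disjoint, so planarity orders their endpoints.

For the last statement, $D(y_i)\ge(\varphi-\varphi')(a_i)$ for even $i$, and the reverse inequality holds for odd $i$. Moreover $y_i<y_{i+1}$. Otherwise the subgradient inequalities for $\varphi$ and $\varphi'$ would reverse the assumed inequality between $a_i$ and $a_{i+1}$.
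\end{proof}

\begin{lemma}\label{conf}
For $\eta>0$ put $Q=\varphi(\eta)+\varphi(-\eta)-2\varphi(0)$ and $m_\eta=(\varphi(\eta)-\varphi(-\eta))/2\eta$. Assume \eqref{path}. If $x$ is $E$-optimal for a tilt $|a|\le\eta/2$, then every entry of $x^j$ is within
\[
C\big((Q+E)/\eta+(j+\log^2N)/\eta^2\big)
\]
of $m_\eta$.
\end{lemma}

\begin{proof}
For all $u$ we have $F(u)\le\varphi(0)+Q/2-\eta|u-m_\eta|$. Hence a maximizer $y_0$ of $F$ is within $Q/2\eta$ of $m_\eta$. Let $u$ be the entry of $x^j$ farthest from $m_\eta$, at distance $d$. By symmetry, suppose it is the rightmost entry. Setting $z_1(i)=u$ for $i\le j$ gives a pattern with tip $u$, and \eqref{path} bounds the change of weight. Comparing $x$ with the best pattern with tip $y_0$, we obtain
\[
F(u)\ge\varphi(0)-E-\tfrac\eta2\big(d+\tfrac Q{2\eta}\big)-C\sqrt{(j+\log^2N)(d+Q/\eta)}.
\]
The two bounds on $F(u)$ give the result.
\end{proof}

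\subsection{Solvable exteriors}

Let $Y_1,\dots,Y_n$ be further independent Brownian motions with drift $-b<0$. Let $Y[t\to\mu]$ be the largest weight of disjoint paths which start at time $t$ on line $n$ and end at the entries of $\mu$ on line $1$. Vertical steps may be shared. With the paths run backwards, $G^{t,n}(\lambda)=Y[t\to\lambda]$ is an exterior. At most $n$ entries of a feasible row exceed $t$.

We recall two known facts. The multi-path values are unchanged if the lines are replaced by their melon \cite[Proposition 4.1]{DOV}. For driftless lines, the melon is the GUE eigenvalue process \cite{OY2}. Also, for fixed $i$, the $i$th largest eigenvalue of an $n\times n$ GUE matrix differs from $2\sqrt n$ by more than $rn^{-1/6}$ with probability at most $Ce^{-cr}$ \cite{LR,DV1}.

\begin{lemma}\label{solv}
Fix $k$. There are absolute constants $c_1,c_2>0$ such that the following holds for $1\le n\le c_1K$ and $G=G^{t,n}$.
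\begin{enumerate}
\item[(a)] $F_k(\mu)=\mathrm{const}+\tilde Y[t\to\mu]$, where $\tilde Y$ has the law of $Y$ and is independent of $B_1,\dots,B_k$.
\item[(b)] W.o.p., for $|a|\le b/2$,
\[
\varphi(a)=\mathrm{const}+ta+\frac n{b-a}+O\big(b^{-1}K^{1/3}\log^2N\big).
\]
If $n\asymp K$, then w.o.p., for rows with all $\mu_i-t\asymp n/b^2$,
\[
F_k(\mu)=\mathrm{const}+\sum_i\big(2\sqrt{n(\mu_i-t)}-b(\mu_i-t)\big)+O\big(b^{-1}n^{1/3}\log^2N\big).
\]
\item[(c)] W.o.p., every feasible row of rank $k$ is the source of an optimal flow whose top row has no entry in $(t,t+c_2K/b^2)$. If $k=1$ and the source is at most $t+K/b^2$, then all optimal top rows lie in $[t,t+CK/b^2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For one line $Y$ and one line $B$, put
\[
X=Y+B,\qquad M(u)=\max_{u'\ge u}X(u'),\qquad \tilde B=M-Y,\qquad\tilde Y=M-B.
\]
By the Burke theorem \cite{OY1}, the increments of $(\tilde B,\tilde Y)$ have the law of those of $(B,Y)$. Their increments on $[t,\infty)$ are independent of the queue length $M(t)-X(t)$, which is exponential with rate $b$. By considering the cases $M(p)=M(q)$ and $M(p)>M(q)$, one checks that
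\begin{equation}\label{minmax}
\max_{[p,q]}X+\min_{[p,q]}(2M-X)=M(p)+M(q).
\end{equation}

Let $Y$ lead from a row $\mu'$ to a row $\mu$, both of rank $j+1$. Let $B$ then lead to a row $\nu$ of rank $j$. The weight is $\sum X(\mu_i)-\sum Y(\mu_i')-\sum B(\nu_i)$. Each $\mu_i$ ranges freely over
\[
I_i=[\max(\mu_i',\nu_{i-1}),\min(\mu_{i+1}',\nu_i)],
\]
where $I_{j+1}$ is a half-line. The finite endpoints of these intervals are exactly the entries of $\mu'$ and $\nu$. By \eqref{minmax}, the maximum over $\mu$ equals
\[
\max_{\rho_i\in I_i,\ i\le j}\Big[\sum\tilde B(\mu_i')-\sum(\tilde B+\tilde Y)(\rho_i)+\sum\tilde Y(\nu_i)\Big].
\]
This is the value for the line $\tilde B$ followed by the line $\tilde Y$. Move $B_K,\dots,B_{k+1}$ in turn through all the $Y$-lines. Each then acts on a row $(t,\dots,t)$ and contributes a constant. This proves (a). If all lines are normalized to vanish at $t$, the constant is the sum of all the queue lengths.

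For (b), remove the drift and let $\mathcal Y_i$ be the melon. Then $\sum_i\mathcal Y_i(\mu_i)\le\tilde Y[t\to\mu]\le\sum_i\mathcal Y_1(\mu_i)$. Apply the eigenvalue bound with $r=\log^2N$, and maximize over $\mu$ to obtain $\varphi$. Part (c) is proved in Appendix \ref{app:gap}.
\end{proof}

\subsection{Proof of Proposition \ref{quad}}

Fix a small constant $b$ and put $e=K^{1/3}\log^2N$. Use the exteriors $G^{t,n}$ with $n\le c_1K$ and integer $t\in[\inf I-2c_1K/b^2,\sup I+K]$. We may assume $c_1\le c_2/4$. Since $b$ is small, $t+c_2K/b^2>\sup I$.

Apply Lemma \ref{cross} with $q=4$ and $G'=G^{t,n}$, choosing flows as in Lemma \ref{solv}(c). We would have $u_3>u_1\ge t$, and hence $u_3>\sup I$. This contradicts $u_3<u_4\in I$. By Lemma \ref{solv}(b), we get the following statement for real $t$ and $n\ge0$ in these ranges.
\begin{itemize}
\item[($*$)] Let $p(a)=\mathrm{const}+ta+n/(b-a)$. Then $\varphi-p$ does not rise, fall and rise again on $[-b/2,b/2]$, each time by more than $Ce$.
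\end{itemize}
Note that $\varphi$ is convex with slopes in $I$. In particular $\tau\ge0$.

\emph{Bound on $\tau$.} Take $n=c_1K/8$, and choose $t$ so that $\varphi-p$ has equal values at $\pm h$. The mean slope of $p$ on $[-b/2,-h]$ is $m-(1+o(1))n/3b^2$. This is less than $\inf I-K$, so $\varphi-p$ rises by at least $cK$ on that interval. If $\tau>2n/b^3$, it then falls on $[-h,0]$ and rises on $[0,h]$, each time by $cKh^2\gg e$. This contradicts ($*$). Hence $\tau\le c_1K/4b^3$.

\emph{Interpolation.} Now let $p$ agree with $\varphi$ at $-h,0,h$. Then $n=\tau b(b^2-h^2)\le c_1K/4$, which is in the allowed range. We claim that, up to an error $Ce(1+a^2/h^2)$,
\[
\varphi\ge p\text{ on }[-b/2,-h]\cup[0,h],\qquad \varphi\le p\text{ on }[-h,0]\cup[h,b/2].
\]
If this failed at a point with $|a|<h$, changing $t$ by $Ce/h$ would produce the alternation forbidden by ($*$). If it failed at a point $a>h$, increasing $n$ by $Ce/h^2$ and adjusting $t$ would do so. For $a<-h$ we decrease $n$ by the same amount. This is impossible only when $n\le Ce/h^2$, and then the required lower bound follows from convexity.

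Reflecting time gives the opposite inequalities for an interpolant of the form $\mathrm{const}+t'a+n'/(b+a)$. Both interpolants equal $\varphi(0)+ma+\tau a^2+O(K|a|^3+Kh^3)$. Finally, $ea^2/h^2\le C(K|a|^3+K^{1/3}\log^6N)$. This proves \eqref{P}. \qed

\medskip
We record two consequences. Difference quotients of \eqref{P} show that any maximizer $y_a$ of $F(y)+ay$ satisfies
\begin{equation}\label{tip}
|y_a-m-2\tau a|\le CK\big(|a|^{3/2}+K^{-1/4}\big).
\end{equation}
By Lemma \ref{conf}, a pattern which is $0$-optimal for the tilt $a$ satisfies
\begin{equation}\label{width}
|x_i^j-m|\le CK\big(|a|+(j/K)^{1/3}+K^{-1/6}\big).
\end{equation}

\subsection{Properties of the coefficient $\tau$}

\begin{lemma}\label{tau}
Let $I$ have length $K$. W.o.p., the following holds for all rows $\lambda,\lambda'\subset I$ of rank $K$ and all exteriors $G$ supported in $I$.
\begin{enumerate}
\item[(a)] $|m(\lambda)-\bar\lambda|\le CK^{1-c}$. Let $x_*$ be optimal for $\lambda$, and let $x$ have top row $\lambda$ and $H(x)\ge H(x_*)-\delta K^2$, where $\delta\ge K^{-1/3}$. Then $\|x^j-x_*^j\|_1\le C\sqrt\delta K^2$ for $j\le K/2$.
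\item[(b)] If $\|\lambda-\lambda'\|_1\le\kappa K^2$, then $|\tau(\lambda)-\tau(\lambda')|\le CK(\sqrt\kappa+K^{-c})$.
\item[(c)] Let $x$ be optimal for $G$, and let $K^{1-c}\le j\le K$. Compute $\tau(x^j)$ in rank $j$, using an interval of length $CK(j/K)^{1/3}$ as provided by \eqref{width}. Then $|\tau(x^j)-\tau(G)|\le CK^{1-c}$.
\item[(d)] If $\sum_i|\lambda_i-\bar\lambda|\ge\kappa K^2$ for a fixed $\kappa>0$, then $\tau(\lambda)\ge c(\kappa)K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $I=[0,K]$ and put $d_j=|x^j|-|x^{j-1}|$. Let $V(\mathbf a)$ be the maximum of $H(x)+\sum a_jd_j$ over patterns with top row $\lambda$. This is a multi-path last passage value from time $0$, across lines with drifts $a_j$. It depends only on their melon, and the law of the melon is symmetric in the drifts \cite{OY2,BBO}. So $\Phi=\E V$ is symmetric, and $\partial_j\Phi=\E d_j$.

Give $j\le K/2$ of the lines a small drift $\alpha$, and the others drift $0$. Let $d^+$ and $d^0$ be the two resulting values of $\E d_i$. Then $jd^++(K-j)d^0=|\lambda|$. To compare $d^+$ with $d^0$, make line $1$ one of the drifted lines and put the others at the top. The maximizing pattern is then $0$-optimal for the tilt $\alpha$, given its own row of rank $\lceil K/2\rceil$. Since $|d_1-d_2|\le x_2^2-x_1^2$, the bound \eqref{width} gives
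\[
|d^+-\bar\lambda|\le|d^+-d^0|\le CK(|\alpha|+K^{-1/6}).
\]
Integrate this in $\alpha$. The variable $V$ is $K$-Lipschitz in the Cameron--Martin norm. A union bound over the $e^{CK\log K}$ rows of a fine grid shows that $|V-\Phi|\le K^{5/3}$ w.o.p., uniformly in $\lambda$ and $\alpha$. Hence every $x$ as in the statement satisfies
\[
\alpha(|x^j|-j\bar\lambda)\le\delta K^2+2K^{5/3}+CK^2|\alpha|(|\alpha|+K^{-1/6}).
\]
Taking $\alpha=\pm c\sqrt\delta$ gives $\big||x^j|-j\bar\lambda\big|\le C\sqrt\delta K^2$. The patterns $x\vee x_*$ and $x\wedge x_*$ satisfy the same hypothesis as $x$, and subtracting their estimates gives the $\ell^1$ bound. Finally, take $x=x_*$, $\delta=K^{-1/3}$ and $j=\lceil K^{7/8}\rceil$. Comparison with \eqref{width} gives the bound on $m(\lambda)$.

(b) By passing through $\lambda\vee\lambda'$, we may assume $\lambda\le\lambda'$. Then $\varphi_{\lambda'}-\varphi_\lambda$ is nondecreasing. Evaluate it at $0$ and $\pm\eta$. By \eqref{P} and (a),
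\[
|\tau(\lambda)-\tau(\lambda')|\,\eta^2\le CK(\kappa+K^{-c})\eta+CK\eta^3+CK^{1/3}\log^6N.
\]
Choose $\eta\asymp(\kappa+K^{-c})^{1/2}$.

(c) Let $a=\pm K^{-c'}(j/K)^{1/3}$, where $c'$ is small compared with the exponents in (a) and (b). Choose a best pattern with tip $y_a$ which interlaces with $x$, and let $\mu$ be its $j$th row. By \eqref{width}, both $\mu$ and $x^j$ lie in one interval of length $CK(j/K)^{1/3}$. By interlacing, $\|\mu-x^j\|_1$ is at most this length. So (a) and (b), in rank $j$, apply to $\mu$ and $x^j$.

The point $y_a$ is also a tilted maximizer for the exterior $\mu$. Apply \eqref{tip} to $G$ and to $\mu$, and subtract the estimates for the two signs of $a$. This gives $|\tau(G)-\tau(x^j)|\le CK^{1-c'/2}$.

(d) Replace the entries which are at most $\bar\lambda$ by their mean $u$. Then replace the remaining entries by their mean $v$. Both $u$ and $v$ are at distance at least $\kappa K/2$ from $\bar\lambda$. Finally pass to $G^{t,n}$, with $n=\lfloor c_1K\rfloor$ and $t=\bar\lambda-n/b^2$. Take $b=b(\kappa)$ so large that the top rows in Lemma \ref{solv}(c) lie in $(u,v)$.

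At each of these three steps, let $G$ be the old exterior and $G'$ the new one. The conclusion of Lemma \ref{cross} with $q=3$ is impossible. In the first two steps it would force $u_1=u_3$. In the last it would force $u_2\in(u,v)\cap\{u,v\}$. Hence
\[
(\varphi-\varphi')(0)\le\max_\pm(\varphi-\varphi')(\pm\eta).
\]
All the linear coefficients are $\bar\lambda+O(K^{1-c})$. Taking $\eta=K^{-c/2}$ in \eqref{P} and Lemma \ref{solv}(b) gives $\tau(\lambda)\ge n/b^3-o(K)$.
\end{proof}

\section{Scale estimate}

\subsection{Statement of the estimate}

Put $K'=\lceil N^{1/10}\rceil$. We couple the weights with the $B_j$ as in Lemma \ref{couple} below, so that $\tau$ is defined on the rows of a tiling.

\begin{prop}\label{scale}
There is a deterministic $W'$ with $1\le W'/(N^{2/3}K'^{1/3})\le\log^CN$ such that the following holds w.o.p. With $\Pw$-probability at least $1-\exp(-cK'^{2/3}N^{1/3})$, the row $y^{K'}$ has diameter at most $W'$ and $\tau(y^{K'})\le CN$. Under the assumptions of Theorem \ref{main}(c), also $\tau(y^{K'})\ge cN$ with probability tending to $1$.
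\end{prop}

\subsection{Preliminary results}

Let $S_j(x)=\sum_{0\le u\le x}(\omega_j^--\omega_j^+)(u)$. These are independent centered random walks with step variance $\beta^2=2\theta^2$. The descending lozenges of column $j$ fill the intervals $(y_{i-1}^{j-1},y_i^j)$, with $y_0^{j-1}=-1$. Hence, up to a constant, the log-weight of the first $K$ columns is \eqref{H} with $S_j$ in place of $B_j$, plus the bounded terms $(\omega_j^0-\omega_j^-)(y_i^j)$. Lattice patterns correspond to strictly increasing integer paths.

\begin{lemma}\label{couple}
One can construct each $B_j$ from column $j$ and independent extra randomness so that, w.o.p., the following holds for all $K\in[K',L]$ and all paths in $[0,N]$ on the first $K$ lines.
\begin{enumerate}
\item[(a)] The weights of a path in $S$ and in $\beta B$ differ by at most $CK\log(2N/K)$.
\item[(b)] Disjoint real paths with distinct integer endpoints can be rounded to disjoint lattice paths with the same endpoints. Each entry moves by at most $K$. The Brownian weight of each path changes by at most $CK\log(2N/K)$.
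\end{enumerate}
\end{lemma}

\begin{proof}
(a) Cut line $j$ into blocks of length $2^{\lceil\log_2(N/j)\rceil}$. Use the coupling of \cite{KMT} independently in each block. The largest error in a block is at most $C\log(2N/j)$ plus a variable with an exponential tail. A path meets $O(K)$ blocks, and there are $e^{O(K)}$ possible sets of such blocks. The logarithmic terms along any path sum to $O(K\log(2N/K))$. A Chernoff bound handles the remaining terms.

(b) Put
\[
z_p'(j)=\min_{j\le j'\le K}\big(\lfloor z_p(j')\rfloor-(j'-j)\big).
\]
These paths are strictly increasing. They satisfy $z_{p+1}'(j+1)\le z_p'(j)$, as one sees term by term, using that the endpoints are distinct. On each line, the new segment adds an interval of length at most $1$ to the old one, and removes one interval. The total length of the path is unchanged, so the removed intervals have total length at most $K$. Up to unit cells, there are $\exp(CK\log(2N/K))$ ordered families of such intervals. For each family the Brownian weight has exponential moment $e^{O(K)}$. A union bound completes the proof.
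\end{proof}

There are at most $\exp(CK^2\log(2N/K))$ lattice patterns of rank $K$. Let $x_*$ be optimal for the row $y^K$. Lemma \ref{couple} gives, for $s>0$,
\begin{equation}\label{near}
\Pw\big(H(y)<H(x_*)-CK^2\log(2N/K)-s\ \big|\ y^K\big)\le e^{-\beta s}.
\end{equation}
Together with Lemma \ref{tau}(a), this locates most lozenges. The next lemma, proved in Appendix \ref{app:edge}, controls the rest.

\begin{lemma}\label{edge}
Let $K\le L$, $\gamma=r/K\le c$, $1\le J\le\gamma^4K$, and let $v\in[\gamma^{-4},N]$ be an integer. W.o.p., for all integers $|x_0|\le N^2$, the following event has $\Pw$-probability at most $e^{-cr\sqrt v}$:
\begin{itemize}
\item $y_K^K\le x_0+vK$;
\item each row $y^j$, $j\le K$, has at most $J$ entries above $x_0+vj$;
\item $y_r^r>x_0+6vr$.
\end{itemize}
\end{lemma}

The reflection $y_i^j\mapsto j-y^j_{j+1-i}$ gives the same statement for the lower edge, with the slope changed by $1$.

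\subsection{Proof of Proposition \ref{scale}}

\emph{One step.} Suppose that $y^K$ has diameter at most $W$. Put
\[
\ell=W/K,\qquad T=K\ell^{3/2},\qquad\Lambda=\min(\ell,K).
\]
Assume that $T\ge N$ and that $\ell$ exceeds a large constant. Fix a small $c_3>0$, and let $\gamma=r/K\in[\Lambda^{-3c_3},\Lambda^{-c_3}]$.

Since $N/K\le\ell^{3/2}$, the estimate \eqref{near} gives $H(y)\ge H(x_*)-\Lambda^{-1/3}K^2\sqrt\ell$, except with probability $\exp(-cK^{5/3}\sqrt\ell)$. By Lemma \ref{tau}(a), after scaling,
\begin{equation}\label{L1}
\|y^j-x_*^j\|_1\le CKW\Lambda^{-1/6},\qquad j\le K/2.
\end{equation}

Let $m=m(y^K)$, $w=CW\gamma^{1/3}$ and $v=\lceil w/r\rceil$. By \eqref{width}, the row $x_*^j$ lies within $w+vj$ of $m$. By \eqref{L1}, at most $J=\lceil K\Lambda^{-1/7}\rceil$ entries of $y^j$ are farther than $2w+vj$ from $m$. For $j>K/2$ there are no such entries, since $vj\ge W$. Lemma \ref{edge} applies on both sides. It shows that $y^r$ has diameter at most $W_{\rm new}=60w$, except with probability $2e^{-cr\sqrt v}$.

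The new parameters satisfy $T_{\rm new}=CT$ and $\ell_{\rm new}=C\ell\gamma^{-2/3}$. Lemma \ref{tau}(c) compares $\tau(y^K)$ with $\tau(x_*^r)$. Lemma \ref{tau}(b) and \eqref{L1} compare the latter with $\tau(y^r)$. Hence
\begin{equation}\label{step}
|\tau(y^r)-\tau(y^K)|\le CT\Lambda^{-c}.
\end{equation}

\emph{Iteration.} Start from $K_0=\min(L,\lfloor\eps_0N\rfloor)$ and $W_0=N$, so that $N\le T_0\le CN$. Take steps with $\gamma\approx\Lambda^{-c_3}$, and use the allowed range of $\gamma$ to land exactly on $K'$. After $i$ steps,
\[
T_i=C^iT_0,\qquad \Lambda_i\ge\min\big(\ell_0^{(1+c)^i},N^{1/10}\big).
\]
There are $O(\log\log N)$ steps, which gives the bounds on $W'$. The errors \eqref{step} sum to at most $CT_0(\ell_0^{-c}+N^{-c})$. At each step $r\sqrt v\ge cr^{2/3}N^{1/3}$, which gives the probability bound.

Initially $\tau\le CT_0$ by Proposition \ref{quad}. Under the assumptions of Theorem \ref{main}(c), we have $K_0=L$, and initially $\tau\ge c(\kappa)T_0$ by Lemma \ref{tau}(d). As $\ell_0\ge1/\eps_0$, the total error is less than half of this if $\eps_0$ is small. \qed

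\section{Convergence to the KPZ--corners process: proof}\label{sec:proof}

From now on $K=\lceil N^{1/600}\rceil$, so $K'\asymp K^{60}$. Let $\cF$ be generated by $\cF_K$, by the $B_j$ with $j>K$, and by an independent copy of the first $K$ columns. We construct $m_N$ and $\sigma_N$ to be $\cF$-measurable. By Fubini's theorem, the auxiliary randomness can be frozen at the end.

\subsection{The rest of the domain as an exterior}

We first find an $\cF$-measurable interval which contains $y^{K'}$. Let $\tilde\omega$ be the environment in which the first $K$ columns are replaced by their copy. Let $y_0$ be the most likely value of $y_1^1$ under $\mathbb P_{\tilde\omega}$. It has probability at least $1/N$. So, by Proposition \ref{scale}, the row $y^{K'}$ is within $W'$ of $y_0$ under $\mathbb P_{\tilde\omega}(\,\cdot\mid y_1^1=y_0)$, up to a very small probability.

Any two rows of rank $K$ give boundary heights which differ by at most $K$. Height functions are stochastically monotone in their boundary values, for arbitrary weights, by the usual Glauber coupling (see \cite{Go}). Since $K'>2K$, under $\Pw$ some entry of $y^{K'}$ is also within $W'$ of $y_0$. Thus, w.o.p.,
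\begin{equation}\label{window}
\Pw(y^{K'}\not\subset I)\le\exp(-cK'^{2/3}N^{1/3}),\qquad I=[y_0-2W',y_0+2W'].
\end{equation}

For $\lambda\subset I$, let $Z(\lambda)$ be the partition function of the part of the domain beyond column $K'$, given $y^{K'}=\lambda$. These numbers are the boundary measurements of a planar bipartite graph. They are therefore the Pl\"ucker coordinates of a point of the totally nonnegative Grassmannian \cite{Lam}.

By \cite[Theorem 6.5]{Po}, every such point is represented by an acyclic planar network drawn in a Young diagram. Its Pl\"ucker coordinates are proportional to weighted sums over families of at most $K'$ vertex-disjoint monotone lattice paths. There are at most $N^{K'^2}$ such families. Split the vertices to impose capacity one, and keep the largest term of each sum. We obtain an $\cF$-measurable exterior $G$ of rank $K'$, supported in $I$, with
\[
\beta G(\lambda)=\log Z(\lambda)+O(K'^2\log N).
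\]

For $k\le K'$, let $\mathsf H_k(x)=F_k(x^k)+H(x)$ on patterns of rank $k$. Lemma \ref{couple} and \eqref{window} give the following comparison w.o.p.
\begin{itemize}
\item[($**$)] Every lattice pattern $x$ of rank $k$ satisfies
\[
\log\Pw(y=x\text{ in rank }k,\ y^{K'}\subset I)\le\beta\big(\mathsf H_k(x)-\max\mathsf H_k\big)+N^{1/4}.
\]
Conversely, within distance $K'$ of every real pattern $x$ with $\mathsf H_k(x)>-\infty$ there is a lattice pattern whose log-probability is at least $\beta(\mathsf H_k(x)-\max\mathsf H_k)-N^{1/4}$.
\end{itemize}
In particular, with probability tending to $1$, the tiling is $CN^{1/4}$-optimal for $G$.

The top row of an optimal pattern has $\Pw$-probability at least $e^{-N^{1/4}}$. It must therefore satisfy the bounds of Proposition \ref{scale}. Lemma \ref{tau}(c), with $j=K'$, gives $\tau(G)\le CN$.

For a lower bound, let $\lambda=y^{K'}$ come from a typical tiling. Then $\varphi_G\ge G(\lambda)+\varphi_\lambda$. At $a=0$ equality holds up to $O(\sqrt{W'}\log N)$, which covers both the error $N^{1/4}$ and the oscillation of $B_1$. By the definition of $\tau$, this gives $\tau(G)\ge\tau(\lambda)-o(N)$. Hence $\tau(G)\ge cN$ in the setting of part (c).

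\subsection{Proof of Theorem \ref{main}}

Measure lengths in units of $N^{2/3}$ and weights in units of $N^{1/3}$. Write $m=m(G)$ and $\tau=\tau(G)\le C$. Proposition \ref{quad} now reads
\begin{equation}\label{P2}
|\varphi(a)-\varphi(0)-ma-\tau a^2|\le\cL:=\log^CN,\qquad|a|\le2K^6.
\end{equation}
The numbers $m$ and $\tau$ depend on the first $K$ columns. We first remove this dependence.

\medskip
\noindent\textbf{Claim I.} \emph{There are $\cF$-measurable $m_N$ and $\tau_N\ge0$ such that, w.o.p., $|m_N-m|\le C/K$ and $|\tau_N-\tau|\le C/K^7$.}

\medskip
Let $\psi$ be the function $\varphi$ computed with $B_2=\dots=B_K=0$. It is $\cF$-measurable. Normalize $B_j(m)=0$ for $j\le K$, which changes $\varphi$ by a constant.

Consider a pattern whose $K$th row $\mu$ has its farthest entry $u$ at distance $d$ from $m$. By \eqref{path}, lines $2,\dots,K$ contribute at most $K^2\sqrt{d+1}$ in absolute value. There is a pattern through $\mu$ with tip $u$. Using \eqref{P2} at $a=\pm2K^6$, we get
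\[
F_K(\mu)\le F(u)+K^2\sqrt{d+1}\le\varphi(0)+CK^{12}-2K^6d+K^2\sqrt{d+1}.
\]
So for $|a|\le K^6$, the maximizers for both $\varphi(a)$ and $\psi(a)$ have $d\le CK^6$. It follows that $|\psi(a)-\varphi(a)|\le CK^5$. Define $m_N$ and $\tau_N$ as the linear and quadratic coefficients of the parabola which agrees with $\psi$ at $0$ and $\pm K^6$. This proves Claim I.

\medskip
Set $\sigma_N=2\min(\tau_N,C)^{2/3}$. Part (c) of the theorem follows.

Suppose first that $\tau_N<\cL^{-4}$. Lemma \ref{conf} with $\eta=\cL^2$ shows that the first $k$ rows of the tiling are within $o(1)$ of $m_N$. Since $\sigma_N\to0$ in this case, (a) holds.

Suppose from now on that $\tau_N\ge\cL^{-4}$. Shift and rescale so that $m_N=0$ and $\tau_N=1$. Normalize $B_j(0)=0$ and $\varphi(0)=0$. The lines $B_1,\dots,B_K$ are still standard Brownian motions independent of $\cF$, and
\begin{equation}\label{P3}
\varphi(a)=a^2+O(\cL^3),\qquad|a|\le K.
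\end{equation}
Consequently, the tilted maximizers satisfy $y_a=2a+O(\cL^2)$ and $F(y_a)=-y_a^2/4+O(\cL^3)$ for $|a|\le K/2$.

Put $\varrho=K^{1/1000}$, and call a row \emph{central} if it lies in $[-\varrho,\varrho]$. Let $y_\pm$ be the maximizers for $a=\pm K^{1/10}$.

\medskip
\noindent\textbf{Claim II.} \emph{W.o.p., for all central rows $\mu$ of rank $k$ and $\nu$ of rank $k-1$,}
\[
F_k(\mu)=O(K^{0.06}),\qquad F_k(\nu\cup y_\pm)=-y_\pm^2/4+O(K^{0.06}).
\]

The upper bounds follow by completing the row to a pattern, with tip $y_\pm$ in the second case, and using \eqref{path}.

For the lower bounds, let $l=\lceil K^{1/200}\rceil$ and let $x$ be a best pattern with tip $y_0$, a maximizer of $F$. We show that $x^l$ has more than $k$ entries on each side of $[-\varrho,\varrho]$.

Suppose that it has at most $k$ entries above $\varrho$. Take $a=a_0l^{1/3}$ with $a_0$ a small constant. Take a best pattern with tip $y_a$ which interlaces with $x$. By Lemma \ref{conf}, its $l$th row $\rho$ lies within $Cl^{1/3}$ of $0$. At most $k+1$ entries of $\rho$ exceed $\varrho$. Lower them to $\varrho$, and call the resulting row $\rho'$. By Lemma \ref{tau}(a),(b) and \eqref{tip}, applied in rank $l$, the tilted maximizers for $\rho$ and $\rho'$ differ by at most $Cl^{1/3}(a_0^{3/2}+l^{-c})$. But the first is $y_a\sim2a_0l^{1/3}$, and the second is at most $\varrho=o(l^{1/3})$. This is a contradiction. The left side is symmetric.

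By interlacing, best patterns with tips $y_\pm$ have at least $k$ entries on each side in rank $l$. They also have an entry at or beyond $y_\pm$. Hence $\mu$ can be joined to $x^l$, and $\nu\cup y_\pm$ can be joined to these rows. All entries involved are $O(K^{1/10})$, by Lemma \ref{conf}. So the first $l$ lines contribute at most $Cl^{3/2}K^{1/20}\le K^{0.06}$. This proves Claim II.

\medskip
Now view $F_K$ as an exterior of rank $K$, and compare it with $G^{t,n}$ over the lines $1,\dots,K$. Take
\[
n=\lfloor K/A_0^3\rfloor,\qquad b=n^{1/3},\qquad t=-b-\delta,\qquad\delta=K^{-1/40},
\]
where $A_0$ is a large constant. Let $F_k^-$ be the resulting function of rank $k$. Let $F_k^+$ be the function obtained from the mirror image of this exterior.

\medskip
\noindent\textbf{Claim III.} \emph{W.o.p., on central rows, $F_k-F_k^-$ is nondecreasing and $F_k-F_k^+$ is nonincreasing in each entry.}

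\medskip
Fix a central $\nu$, and let $D(y)=(F_k-F_k^-)(\nu\cup y)$. By Lemma \ref{solv}(b), for $|y|\le3K^{1/10}$,
\[
F_k^-(\nu\cup y)=\mathrm{const}-(y+\delta)^2/4+O(K^{0.01}).
\]
By Claim II, $D(y)=\mathrm{const}+\delta y/2+O(K^{0.06})$ at $y_\pm$ and at all central points. Since $\delta|y_\pm|\asymp K^{0.075}$, we have $D(y_-)<D(y)<D(y_+)$ for central $y$.

A decrease of $D$ between two central points would therefore give the alternation in Lemma \ref{cross} with $q=4$. By Lemma \ref{solv}(c), we would have $u_3\ge t+c_2K/b^2\ge cA_0^2K^{1/3}$. On the other hand, $u_4$ lies in the $K$th row of an optimal flow from $\nu\cup y_+$. By Claim II, this flow extends to a pattern which is $O(K^{0.06})$-optimal for the tilt $K^{1/10}$. Lemma \ref{conf} with $\eta=K^{1/3}$ gives $u_4\le CK^{1/3}$. For large $A_0$ this contradicts $u_3<u_4$. Reflection gives the statement for $F_k^+$, and Claim III is proved.

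\medskip
\emph{Passage to the limit.} We work conditionally on $\cF$. By Lemma \ref{solv}(a), the functions $F_k^\pm$ are Brownian last passage values, independent of $B_1,\dots,B_k$. By \cite[Theorem 1.1]{DZ} and the reflection symmetry of the limit, each function $\mu\mapsto F_k^\pm(2\mu)$ converges in law to $\mathcal S(0^k,\mu)$. The convergence is locally uniform, up to an additive constant.

Fix $\mu_0=(-R,\dots,-R)$. For rows $\mu$ in $[-R,R]$, Claim III gives
\[
F_k^-(\mu)-F_k^-(\mu_0)\le F_k(\mu)-F_k(\mu_0)\le F_k^+(\mu)-F_k^+(\mu_0).
\]
The outer functions are ordered, tight, and have the same limit law. Their difference therefore tends to $0$ uniformly in probability. It follows that $x\mapsto\mathsf H_k(2x)$ converges in law to $\mathcal E_k$, locally uniformly and up to an additive constant.

We also need the almost maximizers of $\mathsf H_k$ to be tight. They are central, by Lemma \ref{conf} and \eqref{P3}. The uniform upper bound on the top melon curve \cite[Proposition 4.3]{DOV} gives
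\[
F_1^\pm(y)-F_1^\pm(0)\le X-y^2/5,\qquad|y|\le\varrho,
\]
with $X$ tight. By Claim III the same bound holds for $F$. If a pattern has its farthest entry $u$ at distance $d$ from $0$, then $\mathsf H_k\le F(u)+X'(1+d)$. Here $X'$ is tight and comes from the oscillations of $B_1,\dots,B_k$. This proves tightness.

Next we check that $\mathcal E_k$ has a unique maximizer. The function $\mathcal E_k$ is supermodular, as a limit of multi-path values, and it tends to $-\infty$ at infinity. Its maximizers therefore form a compact lattice. Add $a\arctan$ to each of $B_1,\dots,B_j$. The maximum is convex in $a$. By the Cameron--Martin theorem, it is almost surely differentiable at $0$. Hence $\sum_i\arctan x_i^j$ is the same for all maximizers, for each $j$, and the least and greatest maximizers coincide. Consistency in $k$ follows because, for every $k$, the maximizer is the limit of the first $k$ rows of one optimal pattern for $G^{t,n}$.

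Finally, return to the original units. One unit of $x$ has length $s=\sigma_NN^{2/3}$. One unit of $\mathcal E_k$ has log-weight $\beta\sqrt{s/2}=\theta\sqrt s$. The errors in ($**$) are $o(\sqrt s)$, while $K'\ll\sqrt N\ll s$. The event in \eqref{window} has probability $\exp(-C\sqrt s)$ or less for every $C$. Thus ($**$) gives (b). Together with tightness and uniqueness of the maximizer, it also gives (a). \qed

\appendix

\section{The gap in the solvable top row}\label{app:gap}

\begin{proof}[Proof of Lemma \ref{solv}(c)]
By scaling, take $b=1$ and $t=0$, and let all lines vanish at $0$. Each entry $u$ of the top row is the endpoint of one path in the $B$-lines and one in the $Y$-lines. By \eqref{path}, this pair has weight at most $C\sqrt{Ku}-u$.

For the source $0^k$, deleting the rightmost pair and adding a trivial pair at time $0$ gives a feasible flow. So in an optimal flow the rightmost pair has nonnegative weight, and $u\le CK$. For $k=1$ and a source $y\le K$, the same deletion gives a feasible flow with source $0$. By part (a) and \eqref{path}, $F(y)-F(0)\ge-CK$. Hence again $u\le CK$.

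By interlacing, it suffices to prove the gap for the source $0^k$. Let $V_n$ be the optimal value with $n$ lines $Y_i$. By the proof of part (a), $V_n-V_{n-1}$ is a sum of $K-k$ queue lengths. By the Burke theorem they are independent standard exponentials. Hence $V_n-V_{n-1}\ge K/2$ w.o.p.

Let $u$ be the $n$th largest entry of an optimal top row. Delete its pair, at a cost of at most $C\sqrt{Ku}$. At most $n-1$ of the $Y$-lines are now occupied at any time. Whenever line $n$ is occupied, vacate it and occupy instead the vacant line of largest index. This produces disjoint paths in $Y_1,\dots,Y_{n-1}$ with the same endpoints. The newly occupied line moves monotonically in time, and the drifts cancel. So \eqref{path} bounds the change of weight by $C\sqrt{(n+\log^2N)K}$. Therefore
\[
K/2\le C\sqrt{Ku}+C\sqrt{(n+\log^2N)K}.
\]
If $c_1$ is small, then $u\ge c_2K$. The remaining $K-n$ entries equal $0$.
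\end{proof}

\section{Control of the outermost paths}\label{app:edge}

\begin{proof}[Proof of Lemma \ref{edge}]
Extend the columns by independent weights to all of $\mathbb Z$, and put $x_1=x_0+(2J+1)v$. For $J\le n\le2J$, consider $n$ disjoint lattice paths with
\[
z_p(j)\ge x_1+n+v(j-2J)_+,\qquad z_p(K)=x_1+vK+n-p.
\]
Measure their weights from time $x_1+n$. Let $Z_n$ be their partition function and $\mathbb P_n$ their law.

Condition the tiling on $y^K$ and on all paths except the first $J$. Assume the first two conditions of the lemma. Then the first $J$ paths have a lower floor and lower endpoints than the first $J$ paths under $\mathbb P_n$. By monotonicity, the latter dominate them stochastically. Since $x_1+n\le x_0+vr$, it suffices to find an $n$ with
\[
\mathbb P_n\big(z_1(r)>x_1+n+5vr\big)\le e^{-cr\sqrt v}.
\]

Apply Lemma \ref{couple} on an interval of length $2vK$. Put
\[
\mathsf E=2\beta K\sqrt v,\qquad \eps=C\big((J/K)^{1/3}+v^{-1/2}\log v+K^{-1/2}\log N\big).
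\]
The hypotheses make $\eps/\gamma$ as small as we wish. The estimates below hold w.o.p.

\emph{Upper bounds.} There are at most $e^{CK\log v}$ single paths. A Brownian path across $j$ lines in time $u$ has weight at most $2\sqrt{ju}+C\sqrt u\log N$. So the partition function of one path is at most $e^{(1+\eps)\mathsf E}$, and $\log Z_J\le(1+\eps)J\mathsf E$. For $u\ge5vr$,
\[
2\sqrt{ru}+2\sqrt{(K-r)(vK-u)}\le2\sqrt v\,(K-r/2).
\]
Hence the paths with $z_1(r)>x_1+n+5vr$ have total weight at most $\exp((1+\eps)\mathsf E-\beta r\sqrt v)$.

\emph{Lower bound.} Let $h=\lceil\sqrt{K/J}\rceil$. On the lines in $(ih,(i+1)h]$, let path $p\le2J$ be the Brownian geodesic across the time interval of length $vh$ which starts at
\[
x_1+2J+vh\big(i+1+2(2J-p)\big).
\]
Stop each path at its terminal time, and use deterministic segments in incomplete blocks. These paths are disjoint and lie above the floor. The rounding of Lemma \ref{couple} preserves both properties.

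Each path contains at least $K/h-CJ$ complete blocks. Each complete block has mean weight at least $2h\sqrt v(1-Ch^{-2/3})$ by \cite{LR}, and the deterministic segments have mean zero. Gaussian concentration gives $\log Z_{2J}\ge2(1-\eps)J\mathsf E$. Consequently some $n\in(J,2J]$ satisfies
\[
\log Z_n-\log Z_{n-1}\ge(1-3\eps)\mathsf E.
\]

\emph{Deleting a path.} Remove $z_1$ from a configuration counted by $Z_n$. Start each remaining path one line earlier, with the new entry $x_1+n-1$. This maps the remaining paths injectively to a configuration counted by $Z_{n-1}$, and changes their log-weight by $O(n)$. Therefore
\[
\mathbb P_n\big(z_1(r)>x_1+n+5vr\big)\le\frac{Z_{n-1}}{Z_n}\,e^{Cn+(1+\eps)\mathsf E-\beta r\sqrt v}\le e^{Cn+4\eps\mathsf E-\beta r\sqrt v}\le e^{-cr\sqrt v}.\qedhere
\]
\end{proof}

\end{document}
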